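# Lifting the universal character of Vogel's algebra, and the failure of the exceptional series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Patureau-Mirand combined the characters of Vogel's algebra Λ coming from simple Lie superalgebras into one character χ. We lift χ to a strictly finer character. This answers his question: his element $Q$ of degree 23 is nonzero in Λ. We then prove that χ cannot be extended along the whole exceptional line, and that Deligne's conjectural exceptional series does not exist.

## 1. Introduction

### Known results

We work over $\mathbb Q$. Let $F_n$ be the space of connected Jacobi diagrams with $n$ labelled legs and at least one trivalent vertex, modulo AS and IHX. Vogel's algebra Λ is the antisymmetric part of $F_3$. Its product is insertion at a vertex, and its unit is the single vertex $Y$. The Λ-modules $F_2$ and $F_0$ are free on the bubble and on its closure Θ [V].

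The element $2t\in\Lambda$ is $Y$ with a bubble on one leg. The elements $x_n$ satisfy $x_n\Theta=\operatorname{tr}\Psi^{n+1}$, where Ψ is a rung between two strands.

Let $S=\mathbb Q[t,u,v]$, with generators of degrees 1, 2, 3, and put

$$P_{sl}=v+ut,\qquad P_{sl_2}=v-ut+t^3,\qquad P_{ex}=27v+18ut+2t^3,$$

$$P_{osp}=vP_{ex}-8u^2(u-t^2),\qquad \ell_L=9u-\Big(\frac{30}{\dim L+2}-1\Big)t^2,$$

$$\Pi=tP_{sl}P_{osp}P_{sl_2},\qquad P=\Pi P_{ex},\qquad Q=\Pi\,\ell_{G_2}\ell_{F_4}\ell_{E_6}\ell_{E_7}\ell_{E_8}.$$

For $L=sl_2$, $sl_3$ or an exceptional simple Lie algebra, the character $\chi_L$ takes values in $S/(P_{ex},\ell_L)$.

There is a graded homomorphism $\varphi:S_0=\mathbb Q[t]\oplus P_{sl_2}S\to\Lambda$ [K2, V]. The ring $S_0$ is generated by $t$ and polynomials $X_n$ with $\varphi(X_n)=x_n$. These satisfy the linear recurrence with characteristic polynomial

$$(X-t)(X-2t)(X^3-tX^2-2uX-2v).\tag{1}$$

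Call a graded character $\Lambda\to S/J$ *natural* if its composite with φ is the quotient map.

**Theorem (Patureau-Mirand [PM]).** *There is a natural character $\chi:\Lambda\to S/I$, with $I=(P,Q)$, through which the characters of all simple quadratic Lie superalgebras factor.*

Vogel proved that $\varphi(P)=0$. Patureau-Mirand asked whether $\varphi(Q)=0$. He related this to Deligne's conjecture [D] that the exceptional Lie algebras are specializations of one Lie algebra in a tensor category depending on a parameter. Morrison, Snyder and Thurston isolate the existence part as the classical consistency conjecture [MST, Conjecture 1.4].

I know of no earlier answer to either question. The numerical predictions of the series hold through the fifth tensor power [CdM, W2]. The analogous $F_4$ and $E_6$ families were shown by computer to have only finitely many points, by Thurston and by Westbury [W1].

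### New results

**Theorem A.** *For $L=sl_2$ and $sl_3$, the character $\chi_L$ lifts to a natural character*
$$\psi_L:\Lambda\to S/(P_{ex},\ell_L^2).$$

Let $\tilde S$ be the ring of triples $(a,b_{sl_2},b_{sl_3})$ with $a\in S/I$, $b_L\in S/(P_{ex},\ell_L^2)$ and $a\equiv b_L$ modulo $(P_{ex},\ell_L)$.

**Corollary.** *The character χ lifts to $\tilde\chi=(\chi,\psi_{sl_2},\psi_{sl_3}):\Lambda\to\tilde S$, and*
$$\ker(\tilde\chi\varphi)=I':=(P,\ \ell_{sl_2}\ell_{sl_3}Q)\subsetneq I.$$
*The inclusion $S/I'\subset\tilde S$ is an equality in degrees $\ge25$. In particular $t^j\varphi(Q)\ne0$ for all $j\geq0$.*

Call a Lie algebra of dimension $d$ in a $\mathbb Q$-linear symmetric tensor category *exceptional* if its Killing form is nondegenerate, $d+2$ is invertible, and

$$\operatorname{tr}\operatorname{ad}_x^4=\frac5{2(d+2)}\big(\operatorname{tr}\operatorname{ad}_x^2\big)^2.\tag{E}$$

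The category need not be abelian or have finite-dimensional morphism spaces.

**Theorem B.** *The ideal of polynomials that vanish on the dimension of every exceptional Lie algebra is generated by $f_0f_1$, where*
$$f_0=d(d-1)(d-3)^2(d-8)^2(d-14)(d-28)^2(d-52)(d-78)(d-133)(d-248)$$
*and $f_1$ is a nonzero polynomial whose roots, if any, are rational numbers in $[-492,-242]$.*

So $d$ cannot be a free parameter: **Deligne's conjecture and the classical consistency conjecture are false.** There is also no exceptional Lie algebra of dimension 190, the point $E_{7\frac12}$.

The last theorem does not assume (E).

**Theorem C.** *For $L=F_4,E_6,E_7,E_8$, the character $\chi_L$ has no natural lift to $S/(P_{ex},\ell_L^2)$. Hence χ has no natural lift to $S/(P)$, and φ does not induce an isomorphism $S_0/PS\to\Lambda$.*

Theorem C quotes a computer calculation of Kneissler. The proofs of A and B use no machine calculation. I do not decide whether $f_1=1$, or whether $\tilde\chi$ also lands in $S/I'$ in all degrees below 25.

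**Sources of the methods.** Section 3 combines the bicoloured diagrams of [PM] with the idea of a modified trace [GPT]. Sections 4 and 5 use extremal elements [CSUW] to descend the triangle of [DG]. Section 6 adapts the Fierz argument of supersymmetric Yang–Mills theory [BSS], in the spirit of Rost's proof of Hurwitz's theorem [R].

## 2. Conventions

A tensor category is a $\mathbb Q$-linear, additive, idempotent complete, rigid symmetric monoidal category. Scalars are elements of $\operatorname{End}(\mathbf 1)$. Identities written with elements stand for the corresponding polarized identities of morphisms. A *vector* of $X$ is an actual morphism $\mathbf 1\to X$. Throughout, $\epsilon^2=0$.

Let $\mathfrak g$ be a Lie algebra with a nondegenerate invariant symmetric form $\langle\,,\rangle$, copairing $\mathsf c=\sum g_a\otimes g^a$, and Killing form $2h\langle\,,\rangle$. Put

$$\Omega=\sum\operatorname{ad}g_a\otimes\operatorname{ad}g^a=-\Psi,\qquad \beta=(h+6)/3 .$$

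On $\wedge^2\mathfrak g$, the operator Ψ factors through the bracket and satisfies $\Psi^2=h\Psi$.

If $\mathfrak g$ is exceptional, we adjoin a root $h$ of

$$10h^2=(d+2)(h+6)\tag{2}$$

and normalize the form accordingly. This is the free rank two extension $\mathbb Q[d,(d+2)^{-1}]\subset\mathbb Q[h,h^{-1},(h+6)^{-1}]$. Then $\beta d=\frac23(5h-6)(h+1)$, and (E) reads $\operatorname{tr}\operatorname{ad}_x^4=3\beta\langle x,x\rangle^2$.

Polarizing, and using $\operatorname{tr}(\operatorname{ad}_a\operatorname{ad}_b\operatorname{ad}_c)=h\langle[a,b],c\rangle$, we get

$$\begin{aligned}\operatorname{tr}(\operatorname{ad}_a\operatorname{ad}_b\operatorname{ad}_c\operatorname{ad}_z)={}&\beta\big(\langle a,b\rangle\langle c,z\rangle+\langle a,c\rangle\langle b,z\rangle+\langle a,z\rangle\langle b,c\rangle\big)\\&+\tfrac h3\big(\langle[a,b],[c,z]\rangle+\langle[b,c],[z,a]\rangle\big).\end{aligned}\tag{3}$$

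Since $\langle\Omega^2(x\otimes x),y\otimes y\rangle=\operatorname{tr}(\operatorname{ad}_x^2\operatorname{ad}_y^2)$, this gives

$$(\Omega-2)(\Omega+\beta)=\beta\,\mathsf c\mathsf c^*\quad\text{on }\operatorname{Sym}^2\mathfrak g.\tag{4}$$

## 3. Proof of Theorem A

Let $\mathfrak L$ be the split Lie superalgebra $G(3)$ or $F(4)$. We use the following root data, with an isotropic odd root α.

| | $G(3)$ | $F(4)$ |
|---|---|---|
| even roots | $\pm2\delta,\ \pm\theta_i,\ \theta_i-\theta_j$ | $\pm\delta,\ \pm\theta_i,\ \pm\theta_i\pm\theta_j$ |
| odd roots | $\pm\delta,\ \pm\delta\pm\theta_i$ | $\frac12(\pm\delta\pm\theta_1\pm\theta_2\pm\theta_3)$ |
| $(\theta_i,\theta_i),\ (\theta_i,\theta_j),\ (\delta,\delta)$ | $2,\ -1,\ -2$, with $\sum\theta_i=0$ | $1,\ 0,\ -3$ |
| α | $\delta+\theta_1$ | $\frac12(\delta+\theta_1+\theta_2+\theta_3)$ |
| κ | $2\sum\theta_i^2-3\delta^2$ | $3\sum\theta_i^2-\delta^2$ |
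| $\operatorname{str}\operatorname{ad}^2,\ \operatorname{str}\operatorname{ad}^4$ | $2\kappa,\ 2\kappa^2$ | $2\kappa,\ \kappa^2$ |

The last row is computed on the Cartan subalgebra. Restriction of invariant polynomials to that subalgebra is injective [S], so $\mathfrak L$ satisfies (E).

The roots orthogonal to α are $\pm\alpha$ and the roots of a subalgebra $L$. This subalgebra is $sl_2$ for $G(3)$ and $sl_3$ for $F(4)$. Choose root vectors $q_\pm$ for $\pm\alpha$ such that $c=[q_+,q_-]$ acts on the root space of μ by $(\mu,\alpha)$. Let ν be the Cartan element with $\theta_i(\nu)=0$ and $\alpha(\nu)=1$.

The centralizer of $c$ is the direct sum of $L$ and $gl(1|1)=\langle\nu,q_+,q_-,c\rangle$, and these two commute. Let π be the orthogonal projection onto $L^\perp$.

**Lemma 1.** *There is an even self-adjoint operator $\eta=\pi\eta\pi$, commuting with $L$ and $c$, such that $[q_+,[q_-,\eta]]=\pi$. Its supertrace is $35/6$ for $G(3)$ and $50/3$ for $F(4)$.*

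*Proof.* We have $[q_+,[q_-,\nu]]=c$. So where $\operatorname{ad}c$ is invertible, take $\eta=\operatorname{ad}\nu/\operatorname{ad}c$.

On $gl(1|1)$, consider the operator sending $c$ to ν and killing $\nu,q_+,q_-$. Evaluating on these four vectors shows that it satisfies the required equation. Its supertrace is zero. Take its self-adjoint part.

Thus $\operatorname{str}\eta=\sum_{(\mu,\alpha)\neq0}(-1)^{|\mu|}\mu(\nu)/(\mu,\alpha)$. In the two cases this equals

$$2\left(-\tfrac12+\tfrac12+\tfrac14+\tfrac23+2\right)=\tfrac{35}6,\qquad 2\left(-\tfrac43+6+3+\tfrac23\right)=\tfrac{50}3.\qquad\square$$

Write Φ for the evaluation of diagrams. Let Γ be a diagram whose legs receive elements of $L$, and let $T$ be a set of inner edges. A vertexless circle counts as an inner edge. Let $\Gamma_T$ be the evaluation in $\mathfrak L$ with π inserted on the edges of $T$ and $1-\pi$ on the other inner edges. Then $\Gamma_\emptyset=\Phi_L(\Gamma)$.

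All the tensors being contracted are $q_\pm$-invariant, and $\pi=q_+q_-\cdot\eta$. Hence $\Gamma_T=0$ for $T\ne\emptyset$.

For $T\neq\emptyset$, let $\Gamma'_T$ be obtained by replacing one π by η. The choice of edge does not matter. Indeed, leaving two edges open gives a $q_\pm$-invariant bilinear form $B$, and since $c\cdot\eta=0$,

$$B(\eta,q_+q_-\eta)=-B(q_-q_+\eta,\eta)=B(q_+q_-\eta,\eta).$$

Put $\Gamma'=\sum_{T\ne\emptyset}\Gamma'_T$. This is an invariant tensor on $L$. It is unchanged if edges are subdivided, because $\eta=\pi\eta\pi$. For closed Γ define

$$Z(\Gamma)=\Phi_L(\Gamma)+\epsilon\Gamma'.$$

The vanishing of $\Gamma_T$ for $T\ne\emptyset$ shows that $Z$ is multiplicative under disjoint union.

**Lemma 2.** *Let $K$ be a linear combination of diagrams with $\Phi_{\mathfrak L}(K)=0$. For every closure $\Gamma\circ K$,*
$$Z(\Gamma\circ K)=\epsilon\,\langle\Phi_L(\Gamma),K'\rangle .$$

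*Proof.* First, $\Phi_L(K)=\sum_TK_T=0$. Now fix the part of $T$ outside $K$, counting the gluing edges as outside. If this part is nonempty, put η there. Summing over the choices inside $K$ then produces $\Phi_{\mathfrak L}(K)=0$. The remaining terms give the formula. ∎

For the IHX combination we have $K'=0$, because $L$ is a subalgebra. So $Z$ respects IHX, and it clearly respects AS.

Take the category of diagrams over $\mathbb Q[\epsilon]$ and divide by the morphisms all of whose closures are killed by $Z$. Its ring of scalars is $\mathbb Q[\epsilon]$. It contains a Lie algebra of dimension

$$d=3+\tfrac{35}6\epsilon\qquad\text{or}\qquad d=8+\tfrac{50}3\epsilon.\tag{5}$$

On $L$, the invariant bilinear forms, alternating trilinear forms and symmetric quartic forms each span a line. Apply Lemma 2 to the relations in $\mathfrak L$ for the bubble, for $\lambda\in\Lambda$, and for $\operatorname{tr}\operatorname{ad}_x^4$. In the quotient category we obtain:

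- the bubble is a scalar;
- $\lambda=\psi(\lambda)Y$ for a scalar $\psi(\lambda)\equiv\chi_L(\lambda)$ modulo ε;
- $\operatorname{tr}\operatorname{ad}_x^4$ is a multiple of $\langle x,x\rangle^2$.

Since $Z(\Theta)$ is a unit, ψ is a well-defined character and the bubble is $2\psi(t)$. Contracting two legs of the last relation forces the constant in (E). So this Lie algebra is exceptional.

Define $t,u,v\in\mathbb Q[\epsilon]$ by $t=\psi(t)$, $9u=(\frac{30}{d+2}-1)t^2$ and $P_{ex}=0$. In homogeneous form, (4) says

$$\Psi^2-\tfrac t3\Psi-2(u+\tfrac{t^2}9)=(u+\tfrac{t^2}9)\,\mathsf c\mathsf c^*\quad\text{on }\operatorname{Sym}^2 .$$

Hence $\psi(x_n)=\operatorname{tr}\Psi^{n+1}/(2td)$ is a universal homogeneous polynomial of degree $n$ in $t,u$, and these polynomials satisfy the recurrence (1). For $n\le5$ they have degree at most 2 in $u$ and agree with $X_n$ at $E_6,E_7,E_8$. So they equal $X_n$ modulo $P_{ex}$ for all $n$. Therefore $\psi\varphi$ is evaluation at $(t,u,v)$.

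By (5), $\ell_L$ evaluates to a nonzero multiple of ε. Evaluation thus identifies the degree $n$ part of $S/(P_{ex},\ell_L^2)$ with $\mathbb Q[\epsilon]$ for each $n\ge2$. In degrees 0 and 1, Λ is spanned by $1$ and $t$. So ψ lifts uniquely to a natural character $\psi_L$. This proves Theorem A. ∎

*Proof of the Corollary.* Modulo $P_{ex}$, the polynomial Π is a nonzero multiple of $t^3u^2(u-t^2)\ell_{sl_2}\ell_{sl_3}$. So $\ell_{sl_2}$ and $\ell_{sl_3}$ each divide $Q$ exactly once in $S/(P_{ex})=\mathbb Q[t,u]$. Since $P_{ex}Q\in(P)$, the kernel of $S\to\tilde S$ is $I'$.

In degree $25+j$, the kernel of $\tilde S\to S/I$ has dimension 2. It is spanned by the images of $t^j\ell_{sl_2}Q$ and $t^j\ell_{sl_3}Q$. ∎

## 4. Frames

To prove Theorem B we adjoin a copy of $sl_4$ to an exceptional Lie algebra, while controlling which scalars become zero. The Jacobi identity then forces an equation on $h$.

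A vector $e$ of $\mathfrak g$ is *extremal* if $\Omega(e\otimes e)=2e\otimes e$. Equivalently, $[e,[e,z]]=-2\langle e,z\rangle e$. Then $\operatorname{ad}_e^3=0$. Expanding $\operatorname{ad}_e^2[z,w]$ gives Premet's identity

$$[[e,z],[e,w]]=\langle e,z\rangle[e,w]-\langle e,w\rangle[e,z]-\langle e,[z,w]\rangle e.\tag{6}$$

An *$n$-frame* is a Lie homomorphism $sl_n(\mathbb Q)\to\operatorname{Hom}(\mathbf 1,\mathfrak g)$ that is isometric for the trace form and sends each $E_{ij}$, $i\ne j$, to an extremal vector. A 1-frame is no data.

A two-sided ideal of $U(sl_n)$ containing a power of $E_{12}$ has finite codimension. This follows from PBW, since $sl_n$ has a basis of conjugates of $E_{12}$. The quotient is semisimple by Weyl's theorem.

Given a frame, $E_{ij}^2$ kills $sl_n^\perp$. Therefore

$$\mathfrak g=sl_n\oplus\bigoplus_{k=0}^{n-1}\wedge^k\mathbb Q^n\otimes M_k\tag{7}$$

for some objects $M_k$. Each root space of $sl_n$ in $\mathfrak g$ is thus a copy of $\mathbf 1$. Let $\theta_1,\dots,\theta_n$ now be the weights of $\mathbb Q^n$, and put

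$$U=\mathfrak g_{\theta_n},\qquad N=\mathfrak g_{-\theta_n}=U^*,\qquad \mathfrak l=\mathfrak g_0 .$$

For $n=1$ all three equal $\mathfrak g$.

**Lemma 3.** *Suppose $e$ is an extremal vector of $U$ and $y$ is a vector of $N$ with $\langle e,y\rangle=1$. Then the frame extends to an $(n+1)$-frame with $E_{n,n+1}=e$.*

*Proof.* We start with Morozov's argument. Put $H=[e,y]$, so that $[H,e]=2e$. We have

$$[\operatorname{ad}_e^{k+1},\operatorname{ad}_y]=(k+1)(\operatorname{ad}_H-k)\operatorname{ad}_e^k .$$

So $\operatorname{ad}_H-k$ maps $\ker\operatorname{ad}_e\cap\operatorname{im}\operatorname{ad}_e^k$ into $\ker\operatorname{ad}_e\cap\operatorname{im}\operatorname{ad}_e^{k+1}$. Since $\operatorname{ad}_e^3=0$, the operator $\operatorname{ad}_H+2$ is invertible on $\ker\operatorname{ad}_e$.

The vector $w=[H,y]+2y$ lies in this kernel. Put $f=y-(\operatorname{ad}_H+2)^{-1}w$. Then $f$ is a vector of $N$, the triple $(e,H,f)$ is an $sl_2$-triple, and $\langle e,f\rangle=1$.

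Let $e_i,H_i,f_i$ be the Chevalley generators of $sl_n$. By (7), $e$ is a lowest and $f$ a highest weight vector, so $[e,f_i]=[f,e_i]=0$. The vector $H$ has weight zero. It therefore acts on $e_i$ and $f_i$ by the scalars $\pm\langle H,H_i\rangle=\pm\theta_n(H_i)$.

These are the Chevalley relations of $sl_{n+1}$. The Serre relations follow from $sl_2$-theory, because each triple acts through a finite-dimensional quotient of $U(sl_2)$. Invariance gives the isometry. Finally, each $E_{ij}$ is conjugate to $\pm e$, so it is extremal. ∎

## 5. Adjoining an extremal vector

Let $\mathfrak g$ be exceptional in a tensor category $\mathcal C$, with an $n$-frame, $n\le3$. We work in the category of additive presheaves on $\mathcal C$. It is abelian, its tensor product is right exact, and $\operatorname{Hom}(\mathbf 1,-)$ preserves colimits.

Let $\rho:\operatorname{Sym}^2U\to\operatorname{Sym}^2\mathfrak g$ be the restriction of $\Omega-2$, and put

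$$\mathcal R=\operatorname{im}\rho^*\subset\operatorname{Sym}^2N,\qquad A=\operatorname{Sym}(N)/(\mathcal R)=\bigoplus_kA_k .$$

The copairing $e=\sum z_j\otimes u_j\in A_1\otimes U$ is the universal extremal vector of $U$. For $z\in N$ write $\bar z=\langle e,z\rangle\in A_1$.

Define $\Omega_0$ like Ω, using the copairing of $\mathfrak l$. It acts on the tensor product of any two $\mathfrak l$-modules. The object $\mathcal R$ is $\mathfrak l$-stable and contains $(\Omega_0-2)\operatorname{Sym}^2N$. In particular $\mathfrak l$ acts on $A$.

Set $p_{n,k}(X)=(X-k+1)(X+\beta-2n+2)\,q_{n,k}(X)$, where

$$q_{1,k}=(X+h)(X+h+k)(X+2h+2k-2),\qquad q_{2,k}=X+h+k-3,\qquad q_{3,k}=1 .$$

**Lemma 4.** *For $k\ge1$, the operator $p_{n,k}(\Omega_0)$ kills the kernel of the multiplication $m:A_k\otimes N\to A_{k+1}$.*

*Proof.* Identify $N\otimes N$ with $A_1\otimes N$. Define $A$-submodules of $A\otimes N$ as follows. Let $K_4=Ae$ if $n=1$, and $K_4=0$ otherwise. Let

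$$K_3=K_4+A[e,\mathfrak g_{-2\theta_n}],\qquad K_2=K_3+A\mathcal R,\qquad K_1=K_2+A\cdot\wedge^2N .$$

As $A$ is a quadratic algebra, $\ker m\subset K_1$. We show that each $K_i$ is $\Omega_0$-stable, and compute the action on the successive quotients in degree $k$. We use the Leibniz and Jacobi identities

$$\Omega_0(\bar z\sigma)=\bar z\,\Omega_0\sigma+[[z,e],\sigma],\qquad [[z,e],s]-[[s,e],z]=[[z,s],e].\tag{8}$$

*On $K_4$.* For $n=1$ we have $\Omega e=-2he$ and $[[z,e],e]=-2\bar ze$. So $\Omega_0$ acts by $-2h-2(k-1)$.

*On $K_3/K_4$.* This quotient is zero for $n=3$. The tensor $[e,w]$ is antisymmetric, so (8) gives

$$\Omega_0[e,w]=\tfrac12\Big[\sum_j[z_j,[u_j,w]],\,e\Big].$$

For $n=2$ we have $w=E_{12}$. Pairing with $E_{21}$ shows that the inner sum is $(\dim U)w$. The Killing form on $H_1$ gives $\dim U=2h-4$. By (6), $[[z,e],[e,w]]=-\bar z[e,w]$. So $\Omega_0$ acts by $-(h-2)-(k-1)$.

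For $n=1$ the inner sum is $2hw$. By (6), $\Omega_0$ acts on the expressions $\bar w_1\cdots\bar w_{k-1}[e,w_k]$ as $-(h+k-1)+J$, where $J=\sum_{i<k}(i\,k)$. On $\operatorname{Sym}^{k-1}\mathfrak g\otimes\mathfrak g$ we have $(J-k+1)(J+1)=0$. So $(\Omega_0+h)(\Omega_0+h+k)$ kills the quotient.

*On $K_2/K_3$.* Let $\sigma\in\mathcal R$ and $l\in\mathfrak l$. Then $\langle l,[\sigma,e]\rangle=\frac12m(l\cdot\sigma)=0$, so $[\sigma,e]=0$. By (8), $[[z,e],\sigma]\in K_3$. It remains to show

$$(\Omega_0+\beta-2n+2)\mathcal R\subset K_4.\tag{9}$$

For $n=1$ this is (4). For $n=2,3$, let $x\in U$ and put $x_i=[E_{in},x]$ for $i<n$. The only ways to write $2\theta_n$ as a sum of two weights of (7) are $\theta_n+\theta_n$ and $(\theta_n-\theta_i)+(\theta_n+\theta_i)$. Hence

$$\Omega(x\otimes x)=\Omega_0(x\otimes x)+\sum_{i<n}\xi_i,\qquad \xi_i=E_{ni}\otimes[x,x_i]+[x,x_i]\otimes E_{ni}.$$

Acting twice with $x_i$ on $E_{ni}\otimes E_{ni}$ gives $2x\otimes x+\xi_i$. This is killed by $\Omega-2$, because $E_{ni}$ is extremal. Therefore $\Omega\rho=\rho(\Omega_0-2n+2)$. By (4), $(\Omega+\beta)\rho=0$. Transposing gives (9).

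*On $K_1/K_2$.* Separating the symmetric and antisymmetric parts in $z,s$ gives $[[z,e],s]\equiv\bar zs+\bar sz$ modulo $K_2$. For $\sigma=\bar ab-\bar ba$, it follows that $\Omega_0\sigma\equiv0$ and $[[z,e],\sigma]\equiv\bar z\sigma$. So $\Omega_0$ acts by $k-1$. ∎

**Remark 5.** For $n=1$, relation (E) was used only in (9). Suppose instead that $(\Omega-2)b(\Omega)=0$ on $\operatorname{Sym}^2\mathfrak g$ for some polynomial $b$. Then Lemma 4 holds for $n=1$ with $b(X)$ in place of $X+\beta$.

**Lemma 6.** *The partial trace of $p_{n,k}(\Omega_0)$ over $N$ acts on $A_k$ by the scalar $c_{n,k}$, where*

$$\begin{aligned}c_{1,k}&=\tfrac23(h+2k)(h+2k+1)(2h+3k)(5h+6k-6)(h+k-1),\\ c_{2,k}&=\tfrac13(h+3k)(h+2k-2)(2h+3k-6),\\ c_{3,k}&=\tfrac13(h+3k-3)(h+2k-6).\end{aligned}$$

*Proof.* Suppose the Casimir of $\mathfrak l$ acts on $N$ by a scalar $C_1$. Since $(\Omega_0-2)\operatorname{Sym}^2N\subset\mathcal R$, it then acts on $A_k$ by $kC_1+2k(k-1)$.

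*The case $n=1$.* The Casimir acts on $A_k$ by $C=2k(h+k-1)$. The partial traces $T_j=\operatorname{tr}_{\mathfrak g}\Omega^j$ are Jacobi diagrams on a line, acting on $A_k$.

In degrees at most 3, such diagrams are spanned by products of chords carrying bubbles. In degree 4 one needs only the further diagram $T_4$ [BN]. A diagram of degree $j\le3$ therefore acts by a universal polynomial in $h,C$ of total degree at most $j$. By (3), the same holds for $j=4$.

Reversing a trace of five adjoint operators changes its sign. So $2T_5$ is a sum of terms in which two adjacent operators are replaced by their commutator. Applying (3) again shows that $T_5$ is a polynomial in $h,C$ of total degree at most 5.

Finally $T_0=d$, and $\beta d$ is quadratic in $h$. Hence, for fixed $k$, the partial trace of $p_{1,k}(\Omega)$ is a universal polynomial in $h$ of degree at most 5.

We evaluate it on $G_2,D_4,F_4,E_6,E_7,E_8$, where $h=4,6,9,12,18,30$. There $A_k$ is the $k$-th Cartan power of $\mathfrak g$, by Kostant's theorem on the quadratic equations of a highest weight orbit. By Lemma 4 the scalar equals $p_{1,k}(2k)\dim A_{k+1}/\dim A_k$. For these six algebras, the dimension formula of [LM] gives

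$$\frac{\dim A_{k+1}}{\dim A_k}=\frac{h+2k+1}{h+2k-1}\cdot\frac{(k+\frac{2h}3)(k+\frac{5h}6-1)(k+h-1)}{(k+1)(k+\frac h6+1)(k+\frac h3)} .$$

Also $p_{1,k}(2k)=(k+1)(2k+\frac h3+2)(2k+h)(3k+h)(4k+2h-2)$. The product is $c_{1,k}$, and six values determine the polynomial.

*The cases $n=2,3$.* Here $\mathfrak l$ is the sum of the diagonal matrices and the centralizer $\mathfrak z=M_0$. The Killing form on $H_1$ gives $\dim N=2h-4$ and $h-3$ respectively.

Apply (E) to $H+z$, with $H$ diagonal and $z\in\mathfrak z$. The terms of degrees 1 and 2 in $z$ give

$$\operatorname{tr}_Nz=0,\qquad \operatorname{tr}_Nz^2=\frac{\beta}{n-1}\langle z,z\rangle .$$

For $n=2$ the first equation comes instead from the self-duality of $N$ as a $\mathfrak z$-module. Self-duality also gives $\operatorname{tr}_N(abc)=\frac\beta2\langle[a,b],c\rangle$ on $\mathfrak z$. The Killing form of $\mathfrak z$ is then $2(h-\beta)\langle\,,\rangle$.

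In the second identity of (8), replace $(e,s)$ by $(u_j,z_j)$ and sum over $j$. This gives

$$C_1z-\tfrac{n-1}n(\dim N)\,z=\sum_j[[z,z_j],u_j].$$

The right side is $[E_{12},[E_{21},z]]=z$ for $n=2$, and 0 for $n=3$. So $C_1=h-1$ and $C_1=\frac23(h-3)$ respectively.

On $A_k\otimes N$ write $\Omega_0=\Omega_{\mathfrak z}+k(n-1)/n$. Let $C'$ be the Casimir of $\mathfrak z$ on $A_k$. We obtain:

| $n$ | $C'$ | $\operatorname{tr}_N1$ | $\operatorname{tr}_N\Omega_{\mathfrak z}$ | $\operatorname{tr}_N\Omega_{\mathfrak z}^2$ | $\operatorname{tr}_N\Omega_{\mathfrak z}^3$ |
|---|---|---|---|---|---|
| 2 | $k(h-3+\frac{3k}2)$ | $2h-4$ | 0 | $\beta C'$ | $-\frac12\beta(h-\beta)C'$ |
| 3 | $\frac23k(h+2k-6)$ | $h-3$ | 0 | $\frac12\beta C'$ | not needed |

Substituting into $p_{2,k}$ and $p_{3,k}$ gives $c_{2,k}$ and $c_{3,k}$. ∎

**Proposition 7.** *There is a tensor functor $\mathcal C\to\mathcal C'$ such that the frame extends to an $(n+1)$-frame in $\mathcal C'$, with the following property. If a scalar $r$ of $\mathcal C$ becomes zero in $\mathcal C'$, then for some $j$*
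$$r\cdot\dim N\cdot\prod_{k=1}^jc_{n,k}=0\quad\text{in }\mathcal C .$$

*Proof.* Over $A\otimes\operatorname{Sym}(U)$ we have the extremal vector $e$ and a tautological vector $y$ of $N$. Let $B$ be the localization of this algebra at $\langle e,y\rangle$. Let $\mathcal C'$ consist of the summands of the $B$-modules $B\otimes X$, for $X\in\mathcal C$. Lemma 3 extends the frame in $\mathcal C'$.

If $r$ becomes zero, then $r\langle e,y\rangle^{j+1}=0$ in $A_{j+1}\otimes\operatorname{Sym}^{j+1}U$ for some $j$. Under duality, $\langle e,y\rangle^{j+1}$ is the quotient map $\operatorname{Sym}^{j+1}N\to A_{j+1}$. So $r$ kills $A_{j+1}$.

Suppose a scalar $r'$ kills $A_{k+1}$. Then $r'(A_k\otimes N)\subset\ker m$, so $r'p_{n,k}(\Omega_0)=0$ by Lemma 4. By Lemma 6, $r'c_{n,k}$ kills $A_k$. Descend in this way to $A_1=N$ and take the trace. ∎

## 6. The constraint imposed by a 4-frame

**Proposition 8.** *Let $\mathfrak g$ have Killing form $2h\langle\,,\rangle$ and a 4-frame. Put $s=\dim M_1$ and $D=\dim M_2$. Then $h=4+s+D$, and*

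$$sD(D-2)(s-2D+4)=0,\tag{10}$$

$$sD(D-1)(D-2)(D-3)(D-4)(D-6)(D-10)=0.\tag{11}$$

*If $\mathfrak g$ is exceptional, then $s=2D-4$ and $h=3D$.*

*Proof.* Write $\Sigma=M_1$ and $W=M_2$. The form of $\mathfrak g$ identifies $M_3$ with $\Sigma^*$. It also induces a nondegenerate symmetric form $(\,,)$ on $W$.

For diagonal $H$, the decomposition (7) gives

$$\operatorname{tr}\operatorname{ad}_H^2=(8+2s+2D)\operatorname{tr}H^2,$$

$$\operatorname{tr}\operatorname{ad}_H^4=(8+2s-4D)\operatorname{tr}H^4+(6+3D)(\operatorname{tr}H^2)^2 .$$

This proves the first and last assertions.

*The Fierz identity.* Let $a_1,\dots,a_4$ be the standard basis of $\mathbb Q^4$. By equivariance,

$$[a\otimes\sigma,b\otimes\sigma']=(a\wedge b)\otimes\Gamma(\sigma,\sigma')$$

for a symmetric map $\Gamma:\Sigma\otimes\Sigma\to W$. Pair the Jacobi identity for $a_1\otimes\sigma$, $a_2\otimes\sigma$, $a_3\otimes\sigma$ with $a_4\otimes\sigma'$. The three terms are equal, so

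$$(\Gamma(\sigma,\sigma),\Gamma(\sigma,\sigma'))=0.\tag{12}$$

*The Clifford relation.* Regard Γ as a family of symmetric maps $\gamma_w:\Sigma\to\Sigma^*$, for $w\in W$. The bracket on $(\mathbb Q^4)^*\otimes\Sigma^*$ similarly gives symmetric maps $\bar\gamma_w:\Sigma^*\to\Sigma$.

Let $x=(a_1\wedge a_2)\otimes w$ and $y=(a_1\wedge a_3)\otimes w$. Then $[x,y]$ has weight $\theta_1-\theta_4$. Pairing with $E_{41}$ gives $[x,y]=\pm(w,w)E_{14}$.

Apply this to $a_4\otimes\sigma$. The terms $[x,[y,a_4\otimes\sigma]]$ and $-[y,[x,a_4\otimes\sigma]]$ are equal, by the symmetry $a_2\mapsto a_3$, $a_3\mapsto-a_2$. Hence $2\bar\gamma_w\gamma_w=\pm(w,w)$.

Rescale $\bar\gamma$ so that $\bar\gamma_w\gamma_w=(w,w)$. Transposing gives $\gamma_w\bar\gamma_w=(w,w)$. So $\Sigma\oplus\Sigma^*$ is a Clifford module over $W$.

*Contractions.* Write γ for both maps, use index notation for $W$, and let $\gamma_{(p)}=\gamma_{\nu_1\dots\nu_p}$ be the antisymmetrized product. The Clifford relation formally implies the usual identities

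$$\gamma^\mu\gamma_{(p)}\gamma_\mu=(-1)^p(D-2p)\gamma_{(p)},\qquad \gamma^\mu\gamma_{\mu\nu_1\dots\nu_p}=\gamma_{\nu_1\dots\nu_p\mu}\gamma^\mu=(D-p)\gamma_{(p)}.\tag{13}$$

For even $p\ge2$ put $\tau_p=\operatorname{tr}_\Sigma\gamma_{(p)}$. Cyclicity of the trace gives $\operatorname{tr}_{\Sigma^*}\gamma_{(p)}=-\tau_p$. Tracing the first identity of (13) over Σ gives $-D\tau_p=(D-2p)\tau_p$. Thus

$$(D-p)\tau_p=0.\tag{14}$$

For $p=1$ and $p=5$, the map $\gamma_{(p)}:\Sigma^*\to\Sigma$ is symmetric. Contract it with two arguments of the polarization of (12), and use (13). This gives, on Σ,

$$2(D-2p)\gamma_{(p)}=\operatorname{tr}_\Sigma(\gamma_{(p)}\gamma^\mu)\,\gamma_\mu.\tag{15}$$

For $p=1$ the right side is $s\gamma_\nu$ plus a term linear in $\tau_2$. Multiply by $(D-2)\gamma^\nu$, use (14), and take the trace. This gives (10).

For $p=5$ the right side is a term linear in $\tau_6$ plus

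$$\sum_i\pm(\tau_4)_{\nu_1\dots\widehat{\nu_i}\dots\nu_5}\,\gamma_{\nu_i}.$$

Multiply (15) on the left by $(D-6)\gamma^{\nu_5\dots\nu_1}$. The $\tau_6$ term vanishes by (14). Each $\tau_4$ term acquires a factor $D-4$ from (13), so it vanishes too. By (13), the left side becomes

$$2(D-10)(D-6)(D-4)(D-3)(D-2)(D-1)D\cdot\mathrm{id}_\Sigma .$$

Taking the trace gives (11). ∎

## 7. Proof of Theorem B

Let $\mathcal C_1$ be the universal tensor category containing an exceptional Lie algebra, defined by generators and relations over $\mathbb Q[d,(d+2)^{-1}]$. The ideal in the theorem is the kernel $(f)$ of $\mathbb Q[d]\to\operatorname{End}(\mathbf 1)$.

**Upper bound.** Adjoin $h$ by (2), and apply Proposition 7 for $n=1,2,3$. We reach a category with a 4-frame. There, by Proposition 8, the scalar

$$r_4=h(h-3)(h-6)^2(h-9)(h-12)(h-18)(h-30)$$

is zero. Going back through Proposition 7 three times, we find $j$ such that

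$$r(h)=r_4\cdot(h-3)(h-2)(5h-6)(h+1)\prod_{k=1}^jc_{1,k}\,c_{2,k}\,c_{3,k}$$

is already zero in $\mathcal C_1$ with $h$ adjoined. The extension (2) is free. So $f\ne0$, and $f(d(h))$ divides $r(h)$ in $\mathbb Q[h,h^{-1},(h+6)^{-1}]$.

All roots of $r$ lie in $\mathbb Z\cup\frac32\mathbb Z\cup\frac65\mathbb Z$. The only $c_{n,k}$ with a positive root are $c_{2,1}$, $c_{3,1}$ and $c_{3,2}$, and these roots are $\frac32$, 4 and 2. The positive roots of $r$ are therefore:

| $h$ | 6/5 | 3/2 | 2 | 3 | 4 | 6 | 9 | 12 | 18 | 30 |
|---|---|---|---|---|---|---|---|---|---|---|
| multiplicity | 1 | 1 | 2 | 2 | 1 | 2 | 1 | 1 | 1 | 1 |
| $d(h)$ | 0 | 1 | 3 | 8 | 14 | 28 | 52 | 78 | 133 | 248 |

Let $d_0$ be a root of $f$ of multiplicity μ. We have $d_0\ne-2$, since $d+2$ is invertible. Both solutions $h_0,h_0'$ of (2) at $d_0$ are roots of $r$ of multiplicity at least μ. In particular $d_0$ is rational.

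If $d_0>-2$, one solution is positive. Then $d_0$ appears in the table, and μ is at most the listed multiplicity.

If $d_0<-2$, both solutions are less than $-6$, hence at most $-7$. They satisfy $(h_0+6)(h_0'+6)=36$. So $d_0=10(h_0+h_0')-2$ lies in $[-492,-242]$.

**Lower bound.** The zero algebra, $osp(1|2)$ and the five exceptional simple Lie algebras give the simple roots of $f_0$. The algebras (5) show that $(d-3)^2$ and $(d-8)^2$ divide $f$.

For the double root at 28, evaluate closed diagrams by the $so_M$ weight system, which is polynomial in $M$, at $M=8+\epsilon$. In $so_M$,

$$\operatorname{tr}\operatorname{ad}_x^4=3(\operatorname{tr}x^2)^2+(M-8)\operatorname{tr}x^4 .$$

In any closure, the term $\epsilon\operatorname{tr}x^4$ is paired with a triality-invariant tensor on $so_8$. So it may be replaced by its triality average, which is a multiple of $\epsilon(\operatorname{tr}x^2)^2$.

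Passing to the quotient category as in Section 3 gives an exceptional Lie algebra of dimension $28+\frac{15}2\epsilon$. Hence $f_0$ divides $f$. ∎

## 8. Proof of Theorem C

We use the following result of Kneissler [K1, §2]. The degree of a diagram here is half its number of vertices.

> A linear combination of connected Jacobi diagrams with unlabelled legs, of degree at most 12, is zero if it is killed by the weight systems of all $gl_M$ and $so_M$ with all their representations.

**Step 1: a relation in $F_4$.** Let $\Psi_{ij}$ add a rung between legs $i$ and $j$. On $F_4$ we have $\Psi_{12}=\Psi_{34}$ and $\Psi_{12}+\Psi_{13}+\Psi_{14}=2t$.

Let $T\in F_4$ be

$$P_{sl_2}\,\Psi(\Psi-2t)(\Psi^3-t\Psi^2-2u\Psi-2v),$$

symmetrized in its input legs 1 and 2. Its coefficients lie in $S_0$ and act through φ. Put $T'=\Psi_{12}T$.

In a simple Lie algebra, the cubic factor kills the complement of the Casimir in $\operatorname{Sym}^2$ [PM, §2.2]. So $T$ and $T'$ vanish for $gl_M$ and $so_M$. They have degrees 10 and 11, so their full symmetrizations are zero. Both are invariant under $(12)$, $(34)$ and $(13)(24)$. Hence

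$$T+(23)T+(24)T=0,\qquad T'+(23)T'+(24)T'=0 .$$

The element $G=(23)T-(24)T$ is antisymmetric in legs 1, 2 and in legs 3, 4. So $t\Psi_{12}G=\Psi_{12}\Psi_{34}G$. This is a tree whose middle edge carries an element of $F_2$ of degree 10. That element is killed by all $gl_M$ and $so_M$, so it is zero.

It follows that $t\Psi_{12}(23)T=t\Psi_{12}(24)T=-\frac t2T'$. Permuting legs, we get

$$2t^2T=t(\Psi_{12}+\Psi_{13}+\Psi_{14})T=tT'-\tfrac t2\big((23)T'+(24)T'\big)=\tfrac32tT'.\tag{16}$$

**Step 2: a category.** Suppose the lift in Theorem C exists. Let $h_0$ be the dual Coxeter number of $L$. Specialize $t$ to $h=h_0+\epsilon$ and $u$ to $\beta-h^2/9$. We obtain a character $\psi:\Lambda\to\mathbb Q[\epsilon]$.

Let $\mathcal C$ be the tensor category of diagrams over $\mathbb Q[\epsilon]$, modulo the relations $\lambda=\psi(\lambda)Y$ and bubble $=2h$. Evaluation in the split form of $L$ is a tensor functor $F$ from $\mathcal C$ to rational vector spaces, with $F(\epsilon)=0$.

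Since $F_0$ is free on Θ, there is an algebra map $Z:\operatorname{End}(\mathbf 1)\to\mathbb Q[\epsilon]$ lifting $F$. It sends the circle to $\dim L$ and $\lambda\Theta$ to $2h\,\psi(\lambda)\dim L$.

The values of $t$ and $P_{sl_2}$ are units. So (16) gives $(\Omega-2)b(\Omega)=0$ on $\operatorname{Sym}^2\mathfrak g$, where

$$b(X)=X(X+2h)(X+\beta)(X+\tfrac{2h}3)(X+\tfrac{4h}3).$$

Let $A$ be the algebra of Section 5 for $n=1$, and let $p_k$ be the polynomial given by Remark 5. Then $p_k(2k)$ is a unit and $m\Omega=2k\,m$. So $p_k(\Omega)/p_k(2k)$ induces a section of $m$. By induction, $A_k$ is a direct summand of $\mathfrak g^{\otimes k}$.

**Step 3: adjoining vectors without killing ε.** Choose a $D_4$ of long roots in $L$, with central simple root α and outer simple roots $\alpha_1,\alpha_2,\alpha_3$. Choose $sl_3\subset L$ so that $E_{12}$ has root α and $E_{31}$ has root $\alpha+\alpha_1+\alpha_2+\alpha_3$.

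Extend scalars to $B=A\otimes\operatorname{Sym}(\mathfrak g)^{\otimes\dim L}$. Extend $F$ by sending the tautological vectors to $E_{12}$ and to a basis of $L$. Then localize the ring of scalars at the kernel of $F$.

We claim that ε remains nonzero. Otherwise $\epsilon a=0$ for some $a:\mathbf 1\to B$ with $F(a)\ne0$. By Step 2, $B$ is a direct sum of summands of tensor powers of $\mathfrak g$. So there is $a_0:\mathbf 1\to\mathfrak g^{\otimes j}$ in $\mathcal C$ with $\epsilon a_0=0$ and $F(a_0)\ne0$.

The tensor $F(a_0)$ is a rational combination of diagrams. It is therefore real for the compact form of $L$, on which the metric is definite. So $F(a_0^*a_0)\ne0$. Then $Z(a_0^*a_0)$ is a unit of $\mathbb Q[\epsilon]$ killed by ε, which is absurd.

Finally, extend scalars to the Henselization $R$ of this local ring. It is faithfully flat, so $\epsilon\ne0$ in $R$. Every vector of $L$ now lifts to a vector of $\mathfrak g$.

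**Step 4: a 4-frame.** Lemma 3 gives a 2-frame lifting the chosen $sl_2\subset L$. We use two facts to continue. Exponentials of nilpotent inner derivations preserve extremality. Also, the lowest graded component of an extremal vector is extremal, because Ω preserves weights.

Lift $E_{23}+E_{31}$ to a vector $w$ of $\mathfrak g_{\theta_2}$. For $c\in R$ consider the extremal vector $\exp\operatorname{ad}(w+cE_{21})\,E_{12}$. Its coefficient along $E_{21}$ is a polynomial in $c$ that reduces to $\frac14-c^2$.

By Hensel's lemma this polynomial has a root lifting $\frac12$. For that root, the component of weight $\theta_2$ is extremal, and it reduces to $-E_{23}$. Lemma 3 now gives a 3-frame lifting $sl_3\subset L$.

Root vectors for $\alpha_1,\alpha_2,\alpha_3$ have weight $-\theta_1$. Lift them to vectors $y_1,y_2,y_3$ of $\mathfrak g_{-\theta_1}$. The extremal vector $\exp\operatorname{ad}(y_1+y_2+cy_3)\,E_{12}$ has components of weights

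$$\theta_1-\theta_2,\qquad-\theta_2,\qquad\theta_3,\qquad\theta_3-\theta_1 .$$

Its coefficient along $E_{31}$ reduces to a nonzero multiple of $c$. Choose a root lifting $c=0$. The component of weight $\theta_3$ is then extremal. It reduces to a nonzero root vector for $\alpha+\alpha_1+\alpha_2$. Lemma 3 gives a 4-frame.

**Step 5: the contradiction.** Since $L$ is exceptional, $D$ reduces to $h_0/3\in\{3,4,6,10\}$, and $s$ reduces to $2h_0/3-4\ne0$. In the local ring $R$, equation (11) therefore forces $D=h_0/3$, and (10) forces $s=2D-4$.

So $h=4+s+D=h_0$, that is, $\epsilon=0$. This contradicts Step 3. ∎
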